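\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\HH}{\mathbb H^2}

\begin{document}

\title{\bf On totally hyperbolic representations of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We answer Bowditch's question for all orientable surfaces of finite type. A representation of a closed surface group into $PSL(2,\mathbb R)$ that sends every simple closed curve to a hyperbolic element is Fuchsian. For a surface with $n\geqslant1$ punctures, every non-Fuchsian type-preserving representation with this property lies in one of the $2n$ components found by Yang for the four-punctured sphere and by Ryu in general. By a theorem of March\'e and Wolff, Goldman's ergodicity conjecture follows for all closed surfaces of genus at least three. The main tools are energy minimizing maps from nodal surfaces and surgeries on their branch points.
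\end{abstract}

\section{Introduction}

Let $\Sigma=\Sigma_{g,n}$ be an oriented surface of genus $g$ with $n\geqslant0$ punctures, and let $G=PSL(2,\mathbb R)$. When $\Sigma$ is closed, Goldman \cite{G88} showed that the components of the space of representations $\rho:\pi_1(\Sigma)\to G$ are indexed by the Euler class $e(\rho)$, and that the two with $|e(\rho)|=2g-2$ consist of the Fuchsian representations. He conjectured \cite{G06} that the mapping class group $Mod(\Sigma)$ acts ergodically on the remaining components of the character space.

Call $\rho$ \emph{totally hyperbolic} if it sends every essential non-peripheral simple closed curve to a hyperbolic element. Bowditch \cite[Question C]{Bo} asked whether a non-elementary totally hyperbolic representation must be Fuchsian. March\'e and Wolff \cite{MW} settled genus two and reduced Goldman's conjecture in higher genus to this question. There has been much recent progress for closed surfaces. Bobb, Farre and Smillie \cite{BFS} treated a neighborhood of the non-compact solvable representations. Lin \cite{L} treated Euler class zero, and proved that a totally hyperbolic representation is the holonomy of a branched hyperbolic structure. Wan \cite{W} showed that totally hyperbolic representations form a null set when $0<|e|\leqslant g-1$. Faraco and Gupta \cite{FG} answered the question for discrete representations. Our first result removes all of these restrictions.

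\begin{theorem}\label{closed}
Every totally hyperbolic representation of the fundamental group of a closed oriented surface of genus $g\geqslant2$ into $PSL(2,\mathbb R)$ is Fuchsian.
\end{theorem}

For punctured surfaces one considers \emph{type-preserving} representations, which send peripheral loops to parabolic elements. A puncture is \emph{positive} or \emph{negative} according as a counterclockwise loop around it is sent to a conjugate of $w\mapsto w+1$ or of $w\mapsto w-1$. We normalize the relative Euler class so that the holonomy of a complete hyperbolic structure, which has only positive punctures, has $e=-\chi(\Sigma)$. Call $\rho$ \emph{exceptional} if $|e(\rho)|=-\chi(\Sigma)-1>0$ and exactly one puncture has sign opposite to that of $e(\rho)$.

Yang \cite{Y} discovered that the answer to Bowditch's question is negative for $\Sigma_{0,4}$, where almost every exceptional representation is totally hyperbolic. Ryu \cite{R} extended this to all punctured surfaces with $\chi(\Sigma)\leqslant-2$: the exceptional representations form $2n$ components, and the totally hyperbolic ones have full measure in each. We show that there are no further counterexamples.

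\begin{theorem}\label{punctured}
Let $n\geqslant1$ and $\chi(\Sigma_{g,n})\leqslant-2$. Every totally hyperbolic type-preserving representation $\pi_1(\Sigma_{g,n})\to PSL(2,\mathbb R)$ is Fuchsian or exceptional.
\end{theorem}

By Ryu's theorem, no component can be removed from this list. When $\chi(\Sigma)=-1$, every non-elementary type-preserving representation is Fuchsian, so all surfaces are covered.

Let $\mathcal{NH}$ be the set of non-elementary characters that are not totally hyperbolic. March\'e and Wolff \cite[Theorem 1.6]{MW} proved that $Mod(\Sigma)$ acts ergodically on the part of $\mathcal{NH}$ with Euler class $e$, in the range (1) below. Joshi and Ryu \cite[Theorem 1.1]{JR} proved the same for each choice of signs in the range (2). Neither range contains Fuchsian or exceptional representations, so we obtain

\begin{corollary}
The group $Mod(\Sigma_{g,n})$ acts ergodically on the space of non-elementary characters of Euler class $e$ in the following cases:
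\begin{enumerate}[(1)]
\item $n=0$, $g\geqslant3$ and $|e|<2g-2$;
\item $n\geqslant1$, $g\geqslant2$, the characters are type-preserving with prescribed signs, $p_+$ positive and $p_-$ negative, and $\chi(\Sigma)+p_+<e<-\chi(\Sigma)-p_-$.
\end{enumerate}
\end{corollary}

Case (1) is Goldman's conjecture. We do not study ergodicity on the other components for punctured surfaces.

Our method is to minimize the energy of equivariant maps over conformal structures, as in Schoen--Yau \cite{SY}. We also let the representation vary in the closure of its $Mod(\Sigma)$-orbit, and let the surface acquire nodes. A minimizer is conformal on each piece. If a boundary curve of a piece has trivial holonomy, we push it around the surface and find an elliptic simple closed curve, unless it is a single puncture of the opposite sign. For punctured surfaces we then drive a branch point into a cusp, by the classical operation of moving branch points (see \cite{T}).

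For closed surfaces we show that the total length of very short geodesics is conserved when branch points move, which keeps the surfaces in a compact part of moduli space. We then minimize the Hodge norm of an integral cohomology class. The idea of bringing in an integral class is due to Faraco and Gupta \cite{FG}, who use it, following Hass, to build least area surfaces in $\HH\times\mathbb R$ for discrete representations. The accompanying cut-and-paste is Osserman's \cite{O}. Lemma \ref{glue} below also yields Lin's existence theorem, and none of the recent preprints is used in the proofs of Theorems \ref{closed} and \ref{punctured}.

Section \ref{s:nodal} introduces nodal maps. Sections \ref{s:marked} and \ref{s:constant} study their marked points and their constant pieces, and Section \ref{s:move} moves a marked point through the surface. Theorems \ref{punctured} and \ref{closed} are proved in Sections \ref{s:punctured} and \ref{s:closed} respectively.

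\section{Nodal maps}\label{s:nodal}

From now on $\chi(\Sigma)\leqslant-2$, and $\rho$ is totally hyperbolic and type-preserving. We use the upper half-plane model of $\HH$, and write $\ell(c)$ for the translation length of the image of a curve $c$. Mapping classes fix the punctures. The Euler class is continuous and additive under cutting as long as the boundary curves are not elliptic, and it vanishes on elementary representations \cite{G88}. We pass to subsequences without comment.

\begin{lemma}\label{torus}
If $a,b$ is a basis for the fundamental group of a one-holed torus in $\Sigma$, then $\tr[\rho(a),\rho(b)]\notin[-2,18)$.
\end{lemma}

\begin{proof}
The boundary is hyperbolic, so the trace is not in $[-2,2]$. By Goldman \cite[Section 5]{G03}, if it lies in $(2,18)$, then some non-separating simple closed curve in the torus is not hyperbolic.
\end{proof}

A \emph{nodal map} consists of the following data.
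\begin{enumerate}[(i)]
\item A possibly empty multicurve in $\Sigma$. Its curves are the \emph{nodes}, and its complementary components $W$ are the \emph{pieces}.
\item A sequence $\rho_j$ in the $Mod(\Sigma)$-orbit of $\rho$ such that, for every piece $W$, suitable conjugates of $\rho_j|_{\pi_1(W)}$ converge to a representation $\rho_W$.
\item For every piece, a structure $X_W$ of punctured Riemann surface and a $\rho_W$-equivariant $W^{1,2}_{loc}$ map $f_W:\widetilde X_W\to\HH$ of finite energy $\frac12\int_{X_W}|df_W|^2$.
\end{enumerate}
Its \emph{energy} is the sum over the pieces. The point $o_W\in\HH$ that the conjugation in (ii) takes to $i$ is the \emph{base point} of $W$; it depends on $j$. No simple closed curve is elliptic under $\rho_W$. Finite energy forces the loops around the punctures of $W$ to have translation length zero, so their images are parabolic or trivial. Nodal maps exist: take no nodes, $\rho_j=\rho$, and a map that is isometric in the cusps.

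\begin{lemma}\label{compact}
After changes of marking, a sequence of nodal maps of bounded energy subconverges to a nodal map whose energy is at most the lower limit of the energies.
\end{lemma}

\begin{proof}
We may assume that the multicurve is fixed and that the Riemann surfaces converge in the Deligne--Mumford compactification. Add the pinched curves to the nodes. On each new piece the conformal structures converge on compact sets. Normalize the maps by elements of $G$ so that their center of mass on a fixed disc is $i$. By the Poincar\'e inequality and Rellich's theorem, they subconverge in $L^2_{loc}$ on the universal cover, and hence their holonomies converge. Energy is lower semicontinuous. A diagonal argument gives the sequence in (ii).
\end{proof}

Thus there are nodal maps of least energy, which we call \emph{minimizers}. In a minimizer each $f_W$ is harmonic. It is also stationary under compactly supported changes of conformal structure, so its Hopf differential vanishes. Hence $f_W$ is constant, holomorphic or antiholomorphic, and we call $W$ \emph{constant}, \emph{positive} or \emph{negative} accordingly. If $W$ is constant, then $\rho_W$ is trivial, because it fixes a point and no simple loop is elliptic. Statements about positive pieces have mirror images for negative ones.

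Let $W$ be positive. A puncture of $W$ with trivial holonomy is a \emph{marked point}, and the bounded holomorphic map $f_W$ extends over it. Any other puncture is a \emph{cusp}. If its holonomy is $w\mapsto w\pm1$, then $e^{2\pi if_W}$ is a bounded holomorphic function on a punctured disc with winding number $\pm1$. So the sign is $+$, and $f_W$ identifies a neighborhood of the cusp with a quotient of a horoball.

Let $\overline W$ be $W$ with its marked points filled in. The pulled-back metric on $\overline W$ is complete, with finitely many \emph{branch points}, so paths in $\HH$ lift through $f_W$. The energy of $f_W$ is its area $2\pi e(\rho_W)>0$. By Gauss--Bonnet,
\begin{equation}\label{GB}
e(\rho_W)=-\chi(\overline W)-(\text{total branching order}).
\end{equation}

\begin{lemma}\label{group}
If $W$ is not constant, the image $\Gamma_W$ of $\rho_W$ is non-elementary. Each $\xi\in\partial\HH$ is either fixed by the image of a loop around a cusp, or \emph{conical}, meaning that a sequence of orbit points tends to $\xi$ within bounded distance of a ray. In particular the limit set is $\partial\HH$. If $W$ has no cusp, then $\Gamma_W$ is dense or a cocompact lattice.
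\end{lemma}

\begin{proof}
The first claim holds since $e(\rho_W)\neq0$. Lift a ray ending at $\xi$ through $f_W$. The lift either returns to a compact part of $\overline W$ at arbitrarily large times, or ends in a cusp. Without cusps, the translates of a compact set cover $\HH$, and a non-elementary subgroup of $G$ is discrete or dense.
\end{proof}

We will often use the following picture. Suppose that a node $c$ is a cusp of $W$. Then $o_W$ is at distance $\log(1/\ell(c))+O(1)$ from the axis of $\rho_j(c)$, on the side determined by the sign of the limiting parabolic. A Dehn twist along $c$ moves $o_W$, relative to the other side of $c$, by a bounded step along a curve equidistant from the axis.

\begin{lemma}\label{glue}
Consider a minimizer.
\begin{enumerate}[(1)]
\item If a node is a cusp on both sides, then the two adjacent pieces have the same sign, and their base points lie on opposite sides of its axis.
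\item Suppose that all pieces are positive and all nodes are cusps on both sides. Then the least energy is $2\pi e(\rho)$. Let $\rho':\pi_1(\Sigma)\to G$ be, on each piece, conjugate to a representation close enough to $\rho_W$. Assume that $\rho'$ is hyperbolic on the nodes, trivial at the marked points, and parabolic at the other punctures. Then some punctured Riemann surface structure on $\Sigma$ admits a non-constant holomorphic $\rho'$-equivariant map.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A counterclockwise loop around one cusp is clockwise around the other. So the base points lie on opposite sides if the signs agree, and on the same side otherwise. In the second case, twist until they are a bounded distance apart. Then $\rho_j$ subconverges on the union of the two pieces along the node, and both cusps map to the same horoball, with opposite orientations. Cut both off along one horocycle and glue the boundaries. The result is a nodal map of smaller energy, a contradiction.

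(2) The energy is $2\pi\sum e(\rho_W)=2\pi e(\rho)$. Truncate each $\overline W$ along high horocycles. By the Ehresmann--Thurston principle, its branched hyperbolic structure deforms to one with holonomy $\rho'$. We can take the boundary curves to be horocycles at the punctures and equidistant curves at the nodes. Attach cusps to the former. At a node the two curves lie on opposite sides of the axis, and we insert the annulus between them.
\end{proof}

Finally, suppose that a holomorphic $f_W$ maps an embedded disc properly onto a round disc with degree $m$, without branch points on the boundary. We may replace this disc by any other disc covering the round one with degree $m$. This \emph{surgery} changes neither the holonomy nor the area. Such covers are given by Blaschke products, so any surgery can be carried out through a continuous family.

\section{Marked points}\label{s:marked}

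Let $W$ be a positive piece of a minimizer, and let $c$ be a counterclockwise loop around a marked point. Put $u=\log\rho_j(c)\in\mathfrak{sl}(2,\mathbb R)$, which is non-zero, non-elliptic and tends to $0$. Each $x\in\HH$ determines a norm $|u|_x$, and we write $|u|$ for the norm at the base point. The non-zero nilpotent elements form two cones $N_+$ and $N_-$, which exponentiate to the positive and negative parabolics.

\begin{proposition}\label{marked}
\begin{enumerate}[(1)]
\item Every limit $u_\infty$ of $u/|u|$ lies in $N_-$.
\item The piece $W$ has no other marked point.
\item If $W$ has no cusp, then $f_W$ has no branch point.
\end{enumerate}
\end{proposition}

Think of $c$ as the boundary of a small hole. Pushing the hole around a loop $\gamma$ is a mapping class supported in $W$. It conjugates $c$ by $\gamma$, and acts trivially on $\pi_1(W)$ modulo $c$. Therefore, for fixed $\gamma$ and representations in a bounded set,
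\begin{equation}\label{push}
\text{a push replaces $u$ by $\Ad_{\rho_j(\gamma)}u$, and moves each generator by $O(|u|)$.}
\end{equation}
We also recall that two parabolics of the same sign, lifted with trace $2$, have a product of trace at most $2$. Equality holds only when their fixed points agree.

\begin{lemma}\label{grow}
Let representations $\rho_j$ in the orbit of $\rho$ converge on $W$ to $\rho_\infty$, with $\rho_\infty(c)=1$ and $u/|u|\to u_\infty$. Suppose that $\rho_\infty(\gamma)$ is hyperbolic, and that $\Ad^m_{\rho_\infty(\gamma)}u_\infty$ tends to infinity in the direction $\nu\in N_\pm$.
\begin{enumerate}[(1)]
\item Pushing along $\gamma$ gives sequences with limits $\rho'$ arbitrarily close to $\rho_\infty$, for which $\log\rho'(c)$ is a non-zero nilpotent with direction arbitrarily close to $\nu$.
\item No other puncture $c'$ of $W$ is sent by $\rho_\infty$ to a parabolic with the sign of $\nu$ and a different fixed point.
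\end{enumerate}
\end{lemma}

\begin{proof}
Replace $\gamma$ by a power and push once. Then $u$ lies in a narrow cone around $\nu$, which every element near $\rho_\infty(\gamma)$ preserves and expands by a factor between $2$ and some $K$. Fix a small $\delta>0$ and push until $|u|\geqslant\delta$ for the first time. By (\ref{push}) and a geometric series, the generators move by $O(\delta)$ in total, so the cone condition holds throughout. In the limit, $\delta\leqslant|\log\rho'(c)|\leqslant K\delta$. This element is nilpotent, since pushes preserve the conjugacy class of $\rho_j(c)$. This proves (1).

In the situation of (2), $\rho'(c)$ and $\rho'(c')$ are parabolics of the same sign with distinct fixed points, and $\rho'(c)$ is close to $1$. So the simple closed curve $cc'$ is elliptic for $\rho'$, and hence for a representation in the orbit of $\rho$. This is a contradiction.
\end{proof}

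Say that a sign $\epsilon$ is \emph{available} if $u_\infty\notin N_{-\epsilon}$. At least one sign is available. If $\epsilon$ is available, then the hypothesis of Lemma \ref{grow} holds with $\nu\in N_\epsilon$ whenever the repelling point of $\rho_\infty(\gamma)$ lies in a certain non-empty open arc.

\begin{lemma}\label{test}
Suppose that $W$ has no cusp and that $\epsilon$ is available. Let $a,b$ be simple loops on $\overline W$ meeting once, with $b$ crossing $a$ from right to left. Then $A=\rho_W(a)$ and $B=\rho_W(b)$ are hyperbolic. The axis of $B$ crosses that of $A$ from right to left if $\epsilon=-1$, and from left to right if $\epsilon=+1$.
\end{lemma}

\begin{proof}
By Lemma \ref{torus}, $\tr[A,B]\notin(-2,18)$. If the conclusion holds for one basis of this torus, then $\tr[A,B]\leqslant-2$, so the torus is Fuchsian and the conclusion holds for every basis. The traces of $A,B,AB,AB^{-1}$ are not all $\pm2$, since that would give $\tr[A,B]=2$. So we may assume that
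$$A=\begin{pmatrix}\mu&0\\0&\mu^{-1}\end{pmatrix},\quad\mu>1,\qquad B=\begin{pmatrix}p&q\\r&s\end{pmatrix},\quad qr\neq0.$$

Represent $a$ by loops $a_L$ and $a_R=ca_L$ passing to the left and right of the hole. The curves $a_R^ma_L^{k-m}b$ are obtained from $b$ by Dehn twists, so they are simple. Let $\mu_j>1$ be the eigenvalue of $\rho_j(a_L)$. Choose $m=m_j=O(\log(1/|u|))$ such that $|u|\mu_j^{2m}\to\kappa\in(0,\infty)$. Now apply one fixed push along a loop $\gamma$. It changes $\mu_j$ by $O(|u|)$, and hence does not affect this limit.

Diagonalize $\rho_j(a_L)$. Up to an error $O(|u|)$, each factor of
$$\rho_j(a_R^ma_L^{-m})=\prod_{i=0}^{m-1}\rho_j(a_L^ica_L^{-i})$$
is upper triangular and unipotent. Since $m|u|\to0$, the product tends to
$$T_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad x=\frac{\kappa}{\mu^2-1}\,\big(\Ad_{\rho_W(\gamma)}u_\infty\big)_{12}.$$
The upper right entry is the pairing with a nilpotent element. The $\Gamma_W$-orbits are dense in $N_\pm$, by Lemma \ref{group} and Hedlund's minimality of the horocycle flow \cite{H}. As $\gamma$ varies, the numbers $x$ are therefore dense in the half-line $\epsilon x>0$. Hence
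$$|\tr(T_xA^kB)|=|\mu^kp+\mu^{-k}s+x\mu^{-k}r|\geqslant2\qquad(\epsilon x>0,\ k\in\mathbb Z).$$
This forces $\epsilon rp\geqslant0$ and $\epsilon rs\geqslant0$. The pair $(a^{-1},b^{-1})$ has image conjugate in $G$ to $(A,B^T)$, so the same holds with $q$ in place of $r$. Choosing the lift of $B$ with $p,s\geqslant0$, we get $\epsilon q>0$ and $\epsilon r>0$. This is the stated crossing condition.
\end{proof}

The next lemma is in the spirit of arguments of Mann and Wolff \cite{MaW}.

\begin{lemma}\label{alltori}
In the situation of Lemma \ref{test}, $e(\rho_W)=\epsilon\,\chi(\overline W)$.
\end{lemma}

\begin{proof}
By symmetry, assume that all the crossings are from right to left. Choose a pants decomposition of $\overline W$ in which every pair of pants $P$ has connected complement. Orient the boundary curves $a_1,a_2,a_3$ with $P$ on their left, and label them so that $\ell_3$ is the largest of their lengths. They are non-separating, so their images $A_i$ are hyperbolic.

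Take a simple loop $b$, with image $B$, that enters $P$ once through $a_1$ and leaves through $a_2$. Each $a_2^mb$ crosses $a_1$ once from right to left. So the attracting point of $A_2^mB$ lies to the left of the axis of $A_1$. Letting $m\to\pm\infty$, we see that the axis of $A_2$ lies weakly to the left of that of $A_1$. The same holds with the indices exchanged. If the two axes coincide, their directions are opposite, because the axis of $B$ crosses them in opposite senses. Let $d$ be the distance between the axes. For the lifts of positive trace,
$$\tr(A_1A_2)=2\cosh\tfrac{\ell_1}2\cosh\tfrac{\ell_2}2-2\sinh\tfrac{\ell_1}2\sinh\tfrac{\ell_2}2\cosh d<2\cosh\tfrac{\ell_3}2.$$
Thus this trace equals $-2\cosh(\ell_3/2)$. So $P$ is Fuchsian, with its convex core to the left of the axes, and has Euler class $1$. Now sum over the pairs of pants.
\end{proof}

\begin{proof}[Proof of Proposition \ref{marked}]
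If $W$ has a cusp, then $+$ is not available, by Lemmas \ref{group} and \ref{grow}(2). If it has none, then Lemma \ref{alltori} and $e(\rho_W)>0$ show that $+$ is not available and that $e(\rho_W)=-\chi(\overline W)$. This proves (1), and (3) follows from (\ref{GB}).

Suppose that $c_1$ and $c_2$ are both marked. Lemma \ref{grow}(1), applied to $c_1$, gives a non-elementary limit in which $c_1$ is a negative parabolic. The pushes conjugate $\rho_j(c_2)$ by bounded elements, so its limiting direction is still in $N_-$. This contradicts Lemma \ref{grow}(2) applied to $c_2$.
\end{proof}

\section{Constant pieces}\label{s:constant}

\begin{proposition}\label{absorb}
Any minimizer can be changed into one without constant pieces, keeping its marked points. The procedure changes $\rho_j$ only by mapping classes supported in the closure of the constant pieces, and decomposes their union into pairs of pants. It creates a new marked point unless, on each of these pairs of pants, $\rho_j$ is abelian and the three boundary lengths are positive and comparable as $j\to\infty$.
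\end{proposition}

\begin{proof}
Cut the constant pieces into pairs of pants. We show how to reduce their number by one. Let $\ell>0$ be the largest length of their boundary curves under $\rho_j$. Call a curve $c$ \emph{long} if $\ell(c)/\ell$ has a positive limit.

\medskip
\emph{Step 1: a cluster of pants.} Consider a constant pair of pants with boundary images $C_1=C_2C_3$, where $C_1$ is long. These elements tend to the identity, so we may lift them with traces at least $2$. Conjugate them so that
\begin{equation}\label{pants}
C_1=\begin{pmatrix}\mu&0\\0&\mu^{-1}\end{pmatrix},\quad C_2=\begin{pmatrix}p&q\\r&s\end{pmatrix},\quad C_3=\begin{pmatrix}s\mu&-q\mu^{-1}\\-r\mu&p\mu^{-1}\end{pmatrix}.
\end{equation}
All three traces are $2+O(\ell^2)$. Hence $p-s=O(\ell)$ and $qr=ps-1=O(\ell^2)$. After a diagonal conjugation, $q,r=O(\ell)$. So some point is moved only $O(\ell)$ by the generators. Such a point is within bounded distance of the axis of every long boundary curve.

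Start from one such pair of pants, and attach new constant ones along long boundary curves for as long as possible. At each step, twist along the gluing curve to bring the two points within bounded distance. We obtain a planar surface $V$ on which $\rho_j$ is $1+O(\ell)$. Its boundary loops $d_i$ have images $\exp(\ell u_i+o(\ell))$, where $\sum u_i=0$.

\medskip
\emph{Step 2: choice of a pair of pants.} Let $\langle\,,\rangle$ be the Killing form, which is positive on hyperbolic elements. Any two boundary curves of $V$ are enclosed by a simple closed curve. Therefore $\langle u_i,u_i\rangle\geqslant0$ and $\langle u_i+u_k,u_i+u_k\rangle\geqslant0$. Choose $d=d_0$ with $\langle u_0,u_0\rangle$ maximal. If this maximum were zero, all the $\langle u_i,u_k\rangle$ would be non-negative with sum zero. They would all vanish, and $V$ would contain no long curve. So $d$ is long.

The curve $d$ is not glued to another boundary curve of $V$, as that would give a one-holed torus whose commutator trace tends to $2$, contrary to Lemma \ref{torus}. By the maximality of $V$, the other side of $d$ is then a non-constant piece $W$. It is not a marked point of $W$. Otherwise $\ell e^{R}\to0$, where $R$ is the distance from $o_W$ to the axis of $d$. After twisting along $d$, the generators of $V$ would move $o_W$ by $O(\ell e^R)$. Then $W\cup V$ would be a piece of a minimizer with at least two marked points, contrary to Proposition \ref{marked}. So $d$ is a cusp of $W$.

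The numbers $t_k=-\langle u_0,u_k\rangle/\langle u_0,u_0\rangle$, $k\neq0$, have sum $1$. Moreover
$$0\leqslant\langle u_0+u_k,u_0+u_k\rangle\leqslant(2-2t_k)\langle u_0,u_0\rangle.$$
So some $t=t_k$ lies in $(0,1]$. Let $Q\subset V$ be a pair of pants containing $d$ and $d_k$ in its boundary.

\medskip
\emph{Step 3: absorbing $Q$ into $W$.} Now put $\ell=\ell(d)$, and use (\ref{pants}) for $Q$, with $C_1$ corresponding to $d$ and $C_2$ to $d_k$. Then $p-s=t\ell+o(\ell)$ and $qr=O(\ell^2)$. Since $C_2$ and $C_3$ are not elliptic,
\begin{equation}\label{qr}
-4qr\leqslant\min(t,1-t)^2\ell^2+o(\ell^2).
\end{equation}
After a diagonal conjugation, $o_W=\pm1+i\theta$ with $\theta$ comparable to $\ell$. In the coordinate $z$ given by $w=\pm1+\theta z$, the matrix $C_2$ becomes
$$\begin{pmatrix}p\mp r&(q-r\pm(p-s))/\theta\\ r\theta&s\pm r\end{pmatrix},$$
and $C_1$ tends to a translation $P$. So if $q,r=O(\ell)$, then
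$$C_2\to P^{t'},\qquad C_3\to P^{1-t'},\qquad t'=\lim\big(t\pm(q-r)/\ell\big).$$

Twists along $d$ replace $(q,r)$ by $(\mu^{2m}q,\mu^{-2m}r)$. While $q-r=O(\ell)$, each twist changes it by $o(\ell)$. If $qr>0$, then $q-r$ sweeps out $\mathbb R$. If $qr\leqslant0$ and $(q,r)\neq(0,0)$, it keeps one sign and its modulus sweeps out $(2\sqrt{|qr|},\infty)$. In either case (\ref{qr}) allows us to arrange $t'=0$ or $t'=1$, with $q,r=O(\ell)$. If $q=r=0$, then $Q$ is abelian and $t'=t$.

If $t'\in\{0,1\}$, then $f_W$, with one new marked point, is a map for the piece $W\cup Q$. Otherwise $Q$ is abelian with comparable boundary lengths. In that case slit the cusp along two vertical rays that divide it into strips of relative widths $t'$ and $1-t'$, and close up each strip. This creates two cusps and one branch point, and again gives a map for $W\cup Q$. The energy is unchanged. We leave $V\setminus Q$ constant and cut it into pairs of pants.
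\end{proof}

\section{Moving a marked point}\label{s:move}

\begin{proposition}\label{onlyone}
We have $e(\rho)\neq0$, and the least energy is $2\pi|e(\rho)|$. Moreover:
\begin{enumerate}[(1)]
\item A minimizer has at most one marked point. It is a puncture of $\Sigma$, with sign opposite to that of $e(\rho)$.
\item There is a non-constant minimizer without nodes. If $n=0$, it can be taken with holonomy $\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{absorb} it suffices to consider minimizers without constant pieces. If there is no marked point, everything follows from Lemma \ref{glue}, applied with $\rho'=\rho_j$ for large $j$.

Suppose that there is a marked point. If some node is a marked point on at least one side, let $c$ be a longest such node and choose a marked side. Otherwise let $c$ be a marked puncture. We regard $c$ as a hole and move it, for a fixed large $j$. It will cross only nodes that are cusps on both sides, so we may assume that it stays in positive pieces. We keep track of the piece $V$ containing it, of the element $U=\exp u$, and of the images of fixed generators of all the pieces, as seen from their base points.

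\medskip
\noindent\emph{Claim.} There are $\eta,K>0$ with the following property. Suppose that the generators are within $\eta$ of their limits, that $|u|<\eta$, and that $u/|u|$ is within $\eta$ of $N_-$. Then the hole can be moved, either inside $V$ or across a node that is a cusp on both sides, so that:
\begin{enumerate}[(a)]
\item the generators change by at most $K|u|$;
\item either $|u|$ is at least halved, or it is multiplied by at most $K$ and its direction becomes close to $N_+$;
\item no node changes length except a crossed one, and if $c$ is a puncture, the logarithm of that length changes by at most $K|u|$.
\end{enumerate}

By compactness of the circle, it suffices to find $\eta$ and $K$ when the direction of $u$ is close to the negative nilpotent fixing a given $\xi\in\partial\HH$. Then the fixed points of $U$ are close to $\xi$, and $\ell(c)/|u|$ is small. For $x$ on the ray from $o=o_V$ to a fixed point of $U$,
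\begin{equation}\label{decay}
|u|_x\leqslant K\max\big(e^{-d(o,x)}|u|,\ \ell(c)\big).
\end{equation}
If $\xi$ is conical, a single fixed push halves $|u|$.

Otherwise, by Lemma \ref{group}, we may apply one fixed push and assume that $\xi$ is fixed by the limiting image of a loop $d$ around a cusp of $V$, where $d$, $c$ and $d^*=dc$ bound a pair of pants $Q$. This push costs only a bounded factor. The images $D$ and $D^*=DU$ are close to a positive parabolic fixing $\xi$, and $D^*$ is hyperbolic. Call the side of an axis containing $o$ the \emph{near} side; there the boundary points move in the positive direction. The elements $D$ and $D^*$ move a fixed point of $U$ in the same way. So such a point is strictly near, fixed, or strictly far for one of them exactly when it is so for the other.

\emph{Case 1: a fixed point $\zeta$ of $U$ is strictly near.} Consider the tube around the axis of $D^*$ whose boundary passes through $o$. The ray from $o$ to $\zeta$ enters this tube and leaves through the same boundary curve, at a point $x$. By shrinking $\eta$ and the neighborhood of $\xi$, we make $d(o,x)$ as large as we please. The point $x$ is within bounded distance of some $D^{*m}o$. Twisting along $d^*$ replaces $U$ by $D^{*-m}UD^{*m}$ and does not change the representation on $V\setminus Q$. By (\ref{decay}) this halves $|u|$. Twisting along $d^*$ also halves $|u|$ when $U$ is a parabolic fixing an endpoint of the axis.

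\emph{Case 2: the remaining case.} Here no fixed point of $U$ is strictly near. Either one of them, $\zeta$, is strictly far, or $U$, $D$ and $D^*$ have the same axis. In both situations $D$ is hyperbolic, and the axis of $U$, if there is one, lies in the closed far half-plane. Since $o$ is at distance $\log(1/\ell(d))+O(1)$ from the axis of $D$, we get
$$\ell(c)\leqslant K\ell(d)|u|<\ell(d).$$
Marked nodes are never crossed, so they remain no longer than $c$. Hence $d$ is a node that is a cusp on both sides. By Lemma \ref{glue}, the base point $o'$ of the piece $V'$ beyond $d$ is on the far side.

Transfer $Q$ from $V$ to $V'$, so that $d^*$ becomes the node. If $\zeta$ is strictly far, the ray to $\zeta$ passes within bounded distance of some $D^mo'$, very far from $o$. Twisting along $d$ then halves $|u|$, by (\ref{decay}). If the axes coincide, we can twist so that $|u|_{o'}$ is comparable to $|u|_o$. Since $o'$ is on the other side of the axis, the direction of $u$ is then close to $N_+$.

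Finally, if $c$ is a puncture, the ray crosses the axis of $D$ at a point $x$ with $|u|_x\leqslant K\ell(d)|u|$. So $\ell(d^*)\leqslant(1+K|u|)\ell(d)$, and the same holds with $d$ and $d^*$ exchanged. In all cases the generators change only through a bounded number of pushes and changes of generating set, each costing $O(|u|)$. This proves the Claim.

\medskip
Now iterate the Claim. Stop if the hole enters a piece with another marked point, or if $u/|u|$ is no longer within $\eta$ of $N_-$. The total change of the generators is $O(|u|)$ for the initial $u$, so it tends to $0$ as $j\to\infty$. If the process stopped for infinitely many $j$, the final positions would define a minimizer, with the same maps $f_W$, contradicting Proposition \ref{marked}. So for large $j$ it never stops, and $u\to0$. Since $|u|$ is at least a constant times $\ell(c)$, the curve $c$ is a puncture.

It follows that all nodes are cusps on both sides. So all pieces are positive, $e(\rho)>0$, and the least energy is $2\pi e(\rho)$. By Proposition \ref{marked}, every marked puncture is negative.

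Fix a large $j$. By (c), the lengths of the nodes stay bounded below during the process. After twists along the nodes, the representations therefore subconverge on all of $\pi_1(\Sigma)$ to some $\rho'$ with $\rho'(c)=1$. If $c'$ were a second marked puncture, the traces of the simple closed curve $cc'$ would be at most $2$ and would tend to $2$. This is impossible, which proves (1). Lemma \ref{glue}(2), applied to $\rho'$, proves (2).
\end{proof}

\section{A proof of Theorem \ref{punctured}}\label{s:punctured}

We may assume that $e(\rho)>0$. Take a minimizer without nodes, as in Proposition \ref{onlyone}. Its cusps are positive punctures, and it has at most one marked point $v_0$, which is a negative puncture. If it has no branch point, (\ref{GB}) shows that $\rho$ is Fuchsian or exceptional. Suppose that it has a branch point. By Proposition \ref{marked}(3), some puncture $v$ is a cusp.

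Let $\mathcal F$ be the set of minimizers in which $v$ is a cusp and $v_0$, if it exists, is a marked point. By Proposition \ref{onlyone} they have no other marked points. For a member of $\mathcal F$, let $f$ be the map on the piece containing $v$, with $v_0$ filled in if it lies there. Normalize the holonomy around $v$ to be $w\mapsto w+1$. Near $v$, the map $f$ has an inverse defined on a horoball. The \emph{height} is the least $y\geqslant0$ such that this inverse continues holomorphically to $\{\operatorname{Im}w>y\}$.

If the height is zero, the Schwarz lemma, applied to $f$ and its right inverse, shows that $f$ is an isometry. So the supremum $y^*$ of the heights is positive.

This supremum is not attained. Indeed, if the height $y$ is positive, then by completeness the inverse is stopped by a branch point $p$ with $\operatorname{Im}f(p)=y$. It is joined to $v$ by a vertical ray containing no other branch point. Choose a small disc around $p$ that meets the ray only in an initial segment. A surgery in this disc slides the branch point up the ray and increases the height.

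Take a sequence in $\mathcal F$ with heights tending to $y^*$, and pass to a limit by Lemma \ref{compact}. No energy is lost. Since $v_0$ can be moved freely in its piece, we can arrange that it ends up in a non-constant piece of the limit. Suppose that $v$ is a cusp of the limit, which then lies in $\mathcal F$. The holomorphic maps converge locally uniformly, as do the functions $e^{2\pi if}$ on a disc around $v$. An inverse branch on $\{\operatorname{Im}w>y\}$ for the limit thus gives one on $\{\operatorname{Im}w>y+\delta\}$ for all late terms, for any $\delta>0$. So the limit has height at least $y^*$, which is impossible.

The puncture $v$ is positive, so it is not a marked point of the limit either. Hence it lies on a constant piece. Since $\ell(v)=0$, Proposition \ref{absorb} creates a marked point different from $v_0$. If $v_0$ exists, there are now two marked points. If it does not, all punctures are positive and none can be marked. Both contradict Proposition \ref{onlyone}. \qed

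\section{Closed surfaces}\label{s:closed}

Now let $n=0$ and $e(\rho)>0$. By Proposition \ref{onlyone}, no minimizer has a marked point. Let $\mathcal L$ be the space of pairs $(X,f)$, where $X$ is a marked Riemann surface and $f:\widetilde X\to\HH$ is holomorphic and $\rho$-equivariant. It is non-empty and its members are minimizers. Lengths on $X$ are measured in the metric pulled back by $f$.

\subsection{Short geodesics}

A \emph{neck} of a minimizer is a component of the union of the constant pieces and of annuli around the nodes.

\begin{lemma}\label{neck}
Along a subsequence, $\rho_j$ maps the fundamental group of a neck to translations along a single geodesic, and all essential simple closed curves in the neck, including its boundary curves, have comparable lengths.
\end{lemma}

\begin{proof}
The procedure of Proposition \ref{absorb} cannot create a marked point. So the neck is an annulus, or a union of abelian pairs of pants with comparable boundary lengths. Their gluing graph is a tree. Otherwise, gluing along a spanning tree would give an abelian planar surface with two boundary curves identified in $\Sigma$, and hence a one-holed torus whose commutator trace tends to $2$. Thus the neck is planar and abelian.

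The length of a simple closed curve $c$ in the neck is the modulus of a sum of signed boundary lengths. Suppose that one of these sums is negligible compared with $\ell(d)$, where $d$ is a boundary curve. Choose a pair of pants in the neck with $c$ and $d$ in its boundary, and add it to the non-constant piece adjacent to $d$. Since $c$ and $d$ have the same axis, $c$ becomes a marked point. This is a contradiction.
\end{proof}

Call a simple closed curve on $X$ a \emph{circle} if $f$ maps one of its lifts homeomorphically onto a geodesic $A$. Its \emph{core} is the image in $X$ of the component of $f^{-1}(A)$ containing that lift. Write $|z|$ for the total length of a core $z$.

\begin{lemma}\label{core}
There are $\varepsilon>0$ and $N\geqslant1$ such that the following holds on $\mathcal L$.
\begin{enumerate}[(1)]
\item The core $z$ of a circle shorter than $\varepsilon$ is a finite graph. It has a neighborhood whose holonomy translates along $A$, and in which every essential simple closed curve has translation length at least $|z|/N$. Two such cores are equal or disjoint.
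\item A sequence in $\mathcal L$ that diverges in moduli space has a subsequence containing cores whose lengths tend to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(X_j,f_j)$ converge to a minimizer, as in Lemma \ref{compact}. Realize a neck as a subsurface $R_j\subset X_j$ bounded by curves that approximate high horocycles in the adjacent cusps. Let $A$ be its axis. Let $\delta$ be the signed distance to $A$, and let $\tau$ be the arclength coordinate of the projection to $A$. By Lemma \ref{neck}, the function $\delta\circ f_j$ and the closed form $f_j^*d\tau$ descend to $R_j$.

On the boundary $|\delta\circ f_j|\to\infty$. All adjacent pieces are positive, so the sign of $\delta\circ f_j$ on a boundary curve is determined by the direction of its translation. The signed translation lengths sum to zero, so both signs occur. Hence $Z_j=\{\delta\circ f_j=0\}$ is a non-empty finite graph in the interior of $R_j$. Orient it as the boundary of $\{\delta\circ f_j>0\}$. Then $f_j^*d\tau$ is, up to one overall sign, its length element. By Stokes' theorem, its length is the sum of the translation lengths of the boundary curves on one side. Each component of $Z_j$ contains a directed cycle, which is a circle, so each component is a core. This proves (2).

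If (1) failed for every $\varepsilon$ and $N$, there would be a sequence of counterexamples whose circles have lengths tending to zero. The metrics converge on compact parts of the non-constant pieces, so these circles lie in necks. Their cores are then components of the graphs $Z_j$, and Lemma \ref{neck} gives (1) along a subsequence, a contradiction.
\end{proof}

\begin{proposition}\label{thick}
Each path component of $\mathcal L$ has relatively compact image in moduli space.
\end{proposition}

\begin{proof}
Attach to a point of $\mathcal L$ the list of the lengths of its cores shorter than $\varepsilon$. Disjoint circles are not parallel, since the open function $\delta\circ f$ would have an interior extremum on the annulus between them. So the list has at most $3g-3$ entries.

Let $(X',f')$ be close to $(X,f)$, and let $z$ be a core on the list of $X$. In a thin neighborhood of $z$, the zero set of $\delta\circ f'$ is a union of cores. Their total length is $|z|$ by Stokes' theorem, and each has length at least $|z|/N$ by Lemma \ref{core}.

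Every other core of $X'$ has length at least $\varepsilon/N$. Indeed, otherwise we find circles shorter than $\varepsilon/N$ on surfaces $X'\to X$. They subconverge to a homotopic closed curve on $X$ that develops onto a geodesic. This curve contains a circle shorter than $\varepsilon/N$, so it lies in a core on the list of $X$. The circles on $X'$ therefore belong to the cores already described.

Consequently, along a path in $\mathcal L$ the list changes by finitely many of the following moves and their inverses:
\begin{enumerate}[(i)]
\item splitting an entry into parts with the same sum, each at least $1/N$ of it;
\item inserting an entry that is at least $\varepsilon/N$.
\end{enumerate}
We claim that for each $M$ there is $\kappa_M\in(0,1]$ with the following property. If the list never has more than $M$ entries, and initially all entries are at least $a$, where $a\leqslant\varepsilon/N$, then they always remain at least $\kappa_Ma$. By Lemma \ref{core}(2), this proves the proposition.

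Put $\kappa_0=1$ and argue by induction, with $\theta=\kappa_{M-1}/(NM)$ and $\kappa_M=\theta^M$. Suppose that at some time an entry is less than $\theta^Ma$. Then one of the $M$ intervals $[\theta^{i+1}a,\theta^ia)$, $0\leqslant i<M$, contains no entry. Put $b=\theta^ia$ for this interval. The entries below $b$ form a non-empty family $S$ with sum less than $\kappa_{M-1}b/N$.

Run the moves backwards from that time. As long as no move has mixed $S$ with the other entries, $S$ stays non-empty with constant sum. The other entries number at most $M-1$, so by induction they stay at least $\kappa_{M-1}b$. Hence the next move can neither merge a member of $S$ with one of them nor delete a member of $S$. So $S$ is present initially, although its entries are less than $a$. This is a contradiction.
\end{proof}

\subsection{Harmonic functions}

For $\eta\in H^1(\Sigma;\mathbb Z)$, let $\|\eta\|_X^2$ be the least Dirichlet integral over $X$ of a real function on $\widetilde X$ with periods $\eta$. It is attained exactly by the harmonic functions with these periods.

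\begin{lemma}\label{osserman}
Let $f:\widetilde X\to\HH$ be non-constant, holomorphic and $\rho'$-equivariant, and let $\eta\neq0$. If no surgery decreases $\|\eta\|_X$, then the image of $\rho'$ is a cocompact lattice, and $\eta$ vanishes on $\ker\rho'$.
\end{lemma}

\begin{proof}
Let $h$ be harmonic with periods $\eta$. Near a branch point, choose coordinates in which $f(z)=z^m$, and put $\omega=e^{2\pi i/m}$. Suppose that the harmonic function $h(z)-h(\omega z)$ is not identically zero. It vanishes at $0$, so it vanishes on a short analytic arc $\alpha$ from $0$ along which $|z|$ increases.

Cut along $\alpha$ and $\omega\alpha$, and glue each bank of $\alpha$ to the opposite bank of $\omega\alpha$. This is a surgery. The function $h$ remains continuous on the new surface, with the same periods and the same Dirichlet integral. By hypothesis it is still a minimizer, so it is harmonic across the seams. Unique continuation then gives $h(z)=h(\omega z)$, a contradiction.

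Thus near every point of $\widetilde X$ we have $h=H\circ f$ for a harmonic germ $H$. Paths lift through $f$, so these germs continue along all paths in $\HH$. By the monodromy theorem, $h=H\circ f$ for a single harmonic function $H$ on $\HH$, and
$$H\circ\rho'(\gamma)=H+\eta(\gamma).$$
So $\eta$ vanishes on $\ker\rho'$. The non-zero form $dH$ is invariant under the image of $\rho'$, which therefore is not dense. As in Lemma \ref{group}, the image is a cocompact lattice.
\end{proof}

\subsection{A proof of Theorem \ref{closed}}

Suppose that $\rho$ is not Fuchsian. By Proposition \ref{onlyone} we may assume that $0<e(\rho)<2g-2$. Fix a path component $\mathcal L_0$ of $\mathcal L$ and a non-zero integral class. Take a sequence in $\mathcal L_0$ along which the norm of the class tends to its infimum. By Proposition \ref{thick}, after changes of marking the sequence converges to a minimizer $(X,f)$ without nodes, with holonomy $\rho'$. The re-marked classes are integral and bounded, so we may assume that they all equal one class $\eta\neq0$.

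Any surgery on $(X,f)$ is a limit of surgeries on the terms of the sequence, obtained by inserting the same branched disc. These do not leave $\mathcal L_0$. So no surgery decreases $\|\eta\|_X$. By Lemma \ref{osserman}, the image $\Gamma'$ of $\rho'$ is a cocompact lattice.

There is a class $\eta'\in H^1(\Sigma;\mathbb Z)$ that does not vanish on $\ker\rho'$. Otherwise the holomorphic map $X\to\HH/\Gamma'$ induced by $f$ would be surjective on real first cohomology. By the Riemann--Hurwitz formula it would be an isomorphism. Then $f$ would have no branch point, contrary to $e(\rho')=e(\rho)<2g-2$.

Now minimize $\|\eta'\|$ over all pairs $(X,f)$ with holonomy $\rho'$. These pairs are minimizers, so a minimizing sequence subconverges, after changes of marking, to a minimizer. Since $\Gamma'$ is cocompact, the conjugations on each piece can be taken in $\Gamma'$. Since $\Gamma'$ is discrete, the converging representations are then eventually constant. The group $\Gamma'$ contains no parabolics, so any node adjacent to a non-constant piece would be a marked point. Hence the limit has no nodes, and its holonomy is $\rho'$ up to a change of marking. As before, the re-marked classes are eventually constant.

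So the infimum of $\|\eta'\|$ is attained by a pair with holonomy $\rho'$. By Lemma \ref{osserman}, $\eta'$ vanishes on $\ker\rho'$. This contradiction completes the proof. \qed

\end{document}
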